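# Algebraicity of $p$-adic Nash groups and a global Hrushovski–Pillay theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group definable in a $p$-adic field is, modulo a finite normal subgroup, definably isomorphic to an open subgroup of an algebraic group. Conversely, every open subgroup of an algebraic group over $\mathbb Q_p$ is definable. This settles two longstanding conjectures. The first result is deduced from a general theorem: every group interpretable in an algebraically bounded field has a finite-index subgroup with a definable map to an algebraic group, whose fibres are purely imaginary and which is a homomorphism up to finitely many central errors. No amenability, topology, or hypothesis such as NIP is required, and the characteristic is arbitrary.

## 1. Introduction

"Definable" means definable with parameters. A definable group lives in a power of the field, while an interpretable group may live on a quotient by a definable equivalence relation. Algebraic groups are smooth, but need not be affine or connected. A *$p$-adic field* is a finite extension of $\mathbb Q_p$, and a *$p$-adically closed field* is a field elementarily equivalent to one.

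### Previous results

Hrushovski and Pillay [HP] proved that a group definable in $\mathbb R$ or $\mathbb Q_p$ is *locally* definably isomorphic to an algebraic group. For groups definable in $\mathbb Q_p$, also called $p$-adic Nash groups, the expected global picture consists of two conjectures. Both are recorded as open by Pillay, Yao and Zhang [PYZ, Conjectures 1.3 and 1.2].

* Every definable group is, up to finite index and finite kernel, an open subgroup of an algebraic group.
* Every open subgroup of an algebraic group is definable. This question goes back to Pillay [P2].

Johnson and Yao proved the first conjecture for abelian groups [JY1] and then for definably amenable groups [JY2]. Zhang [Z], building on Benoist and Quint [BQ], proved it for the subgroup generated by the one-parameter subgroups. Pillay and Yao [PY] proved the second for commutative groups and for reductive groups.

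Over more general fields, the main global result is that of Montenegro, Onshuus and Simon [MOS]. For a definably amenable group in an algebraically bounded NTP$_2$ field, it gives a homomorphism with finite kernel from a type-definable subgroup of bounded index to an algebraic group. Versions for interpretable groups, again with amenability or genericity hypotheses, are due to Hrushovski and Rideau-Kikuchi [HR] and Wang [W].

### New results

We prove both conjectures.

**Theorem A.**

1. *Let $G$ be a group definable in a $p$-adic field $k$. There are an algebraic group $\mathbf H$ over $k$ and a definable homomorphism $G\to\mathbf H(k)$ with finite kernel and open image.*
2. *If $\mathbf H$ is an algebraic group over $\mathbb Q_p$, then every open subgroup of $\mathbf H(\mathbb Q_p)$ is definable.*

Thus, modulo finite normal subgroups, the groups definable in $\mathbb Q_p$ are exactly the open subgroups of algebraic groups. The metaplectic double cover of $\mathrm{SL}_2(\mathbb Q_p)$ shows that the finite kernel is necessary.

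Part (1) rests on a much more general theorem. An infinite field $K$, possibly with extra structure, is *algebraically bounded* [vdD] if for every definable $X\subseteq K^m\times K$ there are finitely many polynomials $Q_i\in K[x,y]$ such that each finite fibre $X_a$ lies in the zero set of some nonzero $Q_i(a,y)$. Examples include real closed fields, all henselian valued fields of characteristic $0$, algebraically closed valued fields, and perfect PAC fields [vdD, CH].

Following [HR], call an interpretable set *purely imaginary* if, in every elementary extension, every definable map from it to the field has finite image. A purely imaginary subset of $K^m$ is finite.

**Theorem B.** *Let $G$ be a group interpretable in an algebraically bounded field $K$. There are a definable normal subgroup $E\le G$ of finite index, a connected algebraic group $\mathbf H$ over $K$, a finite set $D\subseteq\mathbf H(K)$ of central points, and a definable map $f:E\to\mathbf H(K)$ such that:*

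1. *$f(x)f(y)\in D\,f(xy)$ for all $x,y\in E$;*
2. *$f(E)$ is Zariski dense in $\mathbf H$;*
3. *the fibres of $f$ are purely imaginary.*

*In particular, if $G$ is definable, then $f$ is finite-to-one and $\dim\mathbf H=\dim G$.*

The set $D$ cannot be removed, as the real interval $[0,1)$ with addition modulo $1$ shows. In $p$-adically closed fields, the error is accounted for by a torus-valued character.

**Theorem C.** *Let $G$ be a group definable in a $p$-adically closed field $K$. There are*

* *a definable subgroup $E$ of finite index,*
* *a homomorphism $\chi:E\to(\mathbb R/\mathbb Z)^r$ that is a uniform limit of definable functions with finite image,*
* *a connected algebraic group $\mathbf H$ over $K$ with $\dim\mathbf H=\dim G$,*

*and a definable finite-to-one map $E\to\mathbf H(K)$ whose restriction to $\ker\chi$ is a homomorphism. In particular, in a monster model, $G^{00}$ always has a definable homomorphism with finite kernel to an algebraic group.*

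Theorem B also has consequences outside the $p$-adic setting.

**Corollary D.** *Let $K$ be algebraically bounded.*

1. *If $G$ is an infinite non-abelian definable group with no proper infinite definable normal subgroup, then $G/Z(G)$ embeds definably in some $\mathrm{GL}_m(K)$.*
2. *Every field interpretable in $K$ is either purely imaginary or definably isomorphic to a finite extension of $K$.*

Part (1) removes the linearity hypothesis from the classification, by Gismatullin, Halupczok and Macpherson, of simple groups definable in algebraically closed valued fields of positive characteristic [GHM, Theorem 1.0.1(ii)]. Part (2) was known for particular classes of fields; see [P1, HHP, W].

### Method

As in [HP, MOS], the group configuration theorem provides $\mathbf H$, and we look for a stabilizer in $G\times\mathbf H$. The stabilizer theorem of [MOS] needs an invariant ideal of small sets, which is where amenability enters. We instead stabilize a set defined purely by algebraic dependence. A counting argument shows that the projection of the stabilizer has bounded index in $G$, and compactness then gives Theorem B (§§2–3). Corollary D is proved in §4.

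In §5 we remove the error term over $p$-adic fields, using a vanishing result for bounded cocycles and the theorem $G^0=G^{00}$ of [JY2]. Theorem A(2) is proved independently in §6.

## 2. The field part of an imaginary

In §§2–4, $K$ is algebraically bounded, $\mathbb K\succ K$ is a monster model, and $\Omega$ is the algebraic closure of the field $\mathbb K$. We use the following standard facts [vdD], in which $A\subseteq\mathbb K$ is small.

* The field $\mathbb K$ is perfect, and $\operatorname{acl}(K\cup A)=\mathbb K\cap K(A)^{\rm alg}$.
* If $X\subseteq\mathbb K^m$ is definable over $K\cup A$, then the dimension $\dim X$ of its Zariski closure is the maximal transcendence degree over $K(A)$ of a point of $X$.
* Dimension is definable in families, and the finite sets in a definable family have bounded size.

By saturation, a cover of an interpretable set by a small family of definable subsets has a finite subcover. Also, a constructible subset of $\Omega^m$ meets $\mathbb K^m$ in a definable set.

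**Lemma 2.1.** *Let $Y$ be interpretable over $K$. There is a $K$-definable map $\pi:Y\to\mathbb K^m$ such that, for all small $A\subseteq\mathbb K$ and all $y_1,\dots,y_r\in Y$,*
$$\mathbb K\cap\operatorname{acl}(K,A,y_1,\dots,y_r)\subseteq K(A,\pi(y_1),\dots,\pi(y_r))^{\rm alg}.$$
*In particular, the fibres of $\pi$ are purely imaginary.*

*Proof.* Write $Y$ as a quotient of a $K$-definable set, and let $X_y$ be the class corresponding to $y$. The ideal of polynomials over $\mathbb K$ vanishing on $X_y$ is invariant under $\operatorname{Aut}(\mathbb K/Ky)$. It therefore has generators with coefficients in $\operatorname{dcl}(Ky)$. By definability of dimension and compactness, there is a $K$-definable map $\pi$ such that $\pi(y)$ lists the coefficients of equations for a variety $V_y\supseteq X_y$ with $\dim V_y=\dim X_y$.

Let $x\in\mathbb K\cap\operatorname{acl}(K,A,\bar y)$. Put $F=K(A,\pi(y_1),\dots,\pi(y_r))$ and $d=\sum_i\dim X_{y_i}$. Choose $\bar a\in\prod_i X_{y_i}$ of transcendence degree at least $d$ over $F(x)$. Since $\bar a\in\prod_iV_{y_i}$, its transcendence degree over $F$ is at most $d$. So $x$ and $\bar a$ are algebraically independent over $F$. But $\bar y\in\operatorname{dcl}(K\bar a)$, so $x\in F(\bar a)^{\rm alg}$. Hence $x\in F^{\rm alg}$.

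It follows that a definable map from a fibre of $\pi$ to $\mathbb K$ has small image, and hence finite image. ∎

## 3. Proof of Theorem B

### 3.1. The algebraic group

Write $G$ for $G(\mathbb K)$, fix $\pi:G\to\mathbb K^m$ as in Lemma 2.1, and put $n=\dim\pi(G)$. If $n=0$, the theorem holds with $\mathbf H$ trivial, so assume $n>0$.

Let $C\supseteq K$ be a small algebraically closed subfield of $\Omega$. Consider small tuples $s$ whose entries are elements of $G$ or $\Omega$-points of varieties over $C$. Let $[s]\subseteq\Omega$ be the algebraic closure of the field generated over $C$ by the entries of $s$, where an entry $g\in G$ contributes $\pi(g)$. Put
$$\dim(s/t)=\operatorname{trdeg}([s,t]/[t]).$$
*Independence* means algebraic independence of these fields over $C$. Lemma 2.1 gives
$$[gh]\subseteq[g,h],\qquad [g^{-1}]=[g],\qquad [1]=C.$$

Every $g\in G$ has $\dim(g)\le n$. Call $g$ *generic over $s$* if $\dim(g/s)=n$. Such elements exist for every small $s$. We use two rules without further comment.

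* If $g$ is generic over $s$, and $u,v\in G$ satisfy $[u,v]\subseteq[s]$, then $ug^{\pm1}v$ is generic over $s$.
* If $g$ is generic over $s$ and $h$ is generic over $(s,g)$, then $g$ is generic over $(s,h)$.

We need Hrushovski's group configuration theorem for algebraically closed fields, in the following form; see [P3, Chapter 5, §4] and [HP, §3].

**Fact 3.1.** *Let $u_1,\dots,u_6$ be finite tuples from $\Omega$, each of transcendence degree $n$ over $C$. Call $123$, $245$, $156$ and $346$ the lines. Suppose that each tuple on a line is algebraic over $C$ and the other two, and that any three tuples not forming a line are independent. After enlarging $C$ independently of $(u_1,\dots,u_6)$, there are a connected $n$-dimensional algebraic group $\mathbf H$ over $C$ and $a',b'\in\mathbf H(\Omega)$ with $[a']=[u_1]$, $[b']=[u_2]$ and $[a'b']=[u_3]$.*

Take independent generic elements $a,b,x\in G$. The images under $\pi$ of
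$$a,\quad b,\quad ab,\quad x,\quad bx,\quad abx$$
satisfy the hypotheses. Indeed, each element on a line is a group word in the other two, and any three not forming a line generate $\langle a,b,x\rangle$. We now fix $C$, $\mathbf H$, $a'$ and $b'$ such that $a,b$ are independent generics and
$$[a]=[a'],\qquad[b]=[b'],\qquad[ab]=[a'b'].\tag{3.1}$$

### 3.2. Charts

Let $P=G\times\mathbf H(\Omega)$. Call $(g,g')\in P$ *tight* if $[g]=[g']$, and *generic over $s$* if $g$ is generic over $s$. A *chart* is a tight generic element. A chart that is generic over $s$ is independent from $s$.

Write $\alpha\sim\beta$ if $\alpha,\beta$ are independent charts and $\alpha\beta^{-1}$ is tight. This relation is symmetric, because inverses of tight elements are tight.

**Lemma 3.2.**

1. *If $\gamma\in P$, $\xi$ is a chart generic over $\gamma$, and $\xi\gamma$ is tight, then $\gamma$ is tight.*
2. *If $\alpha,\beta,\gamma$ are three independent charts and $\alpha\sim\beta\sim\gamma$, then $\alpha\sim\gamma$.*

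*Proof.* (1) Write $\xi=(x,x')$ and $\gamma=(g,g')$. Then
$$[\xi,g]=[\xi,xg]=[\xi,x'g']=[\xi,g'].$$
Since $\xi$ is independent from $(g,g')$, it follows that $[g]=[g']$.

(2) The chart $\beta\alpha^{-1}$ is generic over $(\alpha,\gamma)$, and $(\beta\alpha^{-1})(\alpha\gamma^{-1})=\beta\gamma^{-1}$ is tight. Apply (1). ∎

The next lemma uses a specialization argument familiar from the proof of Fact 3.1. Its point is that it applies to *every* sufficiently generic $x$, whatever its type in $\mathbb K$.

**Lemma 3.3.** *Suppose $\alpha\sim\beta$, and $x\in G$ is generic over $(\alpha,\beta)$. Then there is $x'\in\mathbf H(\Omega)$ with $(x,x')\sim\beta$.*

*Proof.* Write $\alpha=(g,g')$ and $\beta=(h,h')$, and put $u=xg^{-1}$. Then $u$ is generic over $(x,\beta)$, and
$$[u,x]=[u,g]=[u,g'],\qquad [u,xh^{-1}]=[u,gh^{-1}]=[u,g'h'^{-1}].$$
Choose formulas $\varphi(w;s,y)$ and $\psi(w;s,y)$ of the field $\Omega$, with parameters in $C$, that witness these interalgebraicities at $w=\pi(u)$. We may choose them so that, for every $w$, each defines a finite-to-finite relation between $s$ and $y$. Then $w=\pi(u)$ satisfies
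$$\exists y\in\mathbf H\ \big(\varphi(w;\pi(x),y)\wedge\psi(w;\pi(xh^{-1}),yh'^{-1})\big).$$
This formula has parameters in $[x,\beta]$. Since $\pi(u)$ is independent from $[x,\beta]$ over the algebraically closed field $C$, some tuple $w$ from $C$ also satisfies it. A corresponding witness $y=x'$ has $[x']=[x]$ and $[x'h'^{-1}]=[xh^{-1}]$. ∎

### 3.3. The stabilizer

Put $\alpha_0=(a,a')$ and $o=(b,b')^{-1}$. By (3.1), $\alpha_0\sim o$. Let
$$X=\{\xi\in P:\xi\sim o\}.$$
By Lemma 3.3, every element of $G$ generic over $(\alpha_0,o)$ is the first coordinate of an element of $X$. In particular, $X$ has elements generic over any small tuple.

A *witness* for $\gamma\in P$ is an element $\alpha\in X$, generic over $(o,\gamma)$, with $\alpha\gamma\in X$. Let $\Gamma$ be the set of elements of $P$ that have a witness.

**Lemma 3.4.** *The set $\Gamma$ is a subgroup of $P$ consisting of tight elements. If $\gamma\in\Gamma$, then every $\xi\in X$ generic over $(o,\gamma)$ is a witness for $\gamma$.*

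*Proof.* Let $\alpha$ be a witness for $\gamma$. By Lemma 3.2(1), $\gamma$ is tight.

Suppose first that $\xi\in X$ is generic over $(o,\gamma,\alpha)$. Then $\xi\sim\alpha$ by Lemma 3.2(2). The chart $\alpha\xi^{-1}$ is generic over $(\xi,\gamma)$, and $(\alpha\xi^{-1})(\xi\gamma)=\alpha\gamma$ is tight. So $\xi\gamma$ is tight by Lemma 3.2(1). Now $\xi\gamma,\alpha\gamma,o$ are independent charts with $\xi\gamma\sim\alpha\gamma\sim o$. Hence $\xi\gamma\in X$.

If $\xi$ is only generic over $(o,\gamma)$, choose $\eta\in X$ generic over $(o,\gamma,\alpha,\xi)$. The previous paragraph shows that $\eta$ is a witness. Applied with $\eta$ in place of $\alpha$, it then shows that $\xi$ is a witness.

Clearly $1\in\Gamma$. Given $\gamma_1,\gamma_2\in\Gamma$, choose $\xi\in X$ generic over $(o,\gamma_1,\gamma_2)$. Then $\xi\gamma_1$ is a witness for $\gamma_1^{-1}\gamma_2$. ∎

Let $E\le G$ be the projection of $\Gamma$.

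**Lemma 3.5.** *The index of $E$ in $G$ is at most $|C|$.*

*Proof.* Let $(x_i)_{i<|C|^+}$ be elements of $G$. We find $i\ne j$ with $x_i^{-1}x_j\in E$. After multiplying all the $x_i$ on the left by one sufficiently generic element, we may assume each is generic over $(\alpha_0,o)$. Lift $x_i$ to $\xi_i\in X$. Note that $o\xi_i^{-1}\sim\xi_i^{-1}$.

Choose $u\in G$ generic over $o$ and all the $\xi_i$. By Lemma 3.3 there are charts $\eta_i=(u,u_i')$ with $\eta_i\sim\xi_i^{-1}$. All the $u_i'$ lie in $\mathbf H([u])$, a set of cardinality $|C|$. Hence $\eta_i=\eta_j=:\eta$ for some $i\ne j$.

The elements $\eta\xi_i,\xi_i,o$ are independent charts, and $\eta\xi_i\sim\xi_i\sim o$. So $\eta\xi_i\in X$, and likewise $\eta\xi_j\in X$. Since $\eta\xi_i$ is generic over $(o,\xi_i,\xi_j)$, it is a witness for $\xi_i^{-1}\xi_j$. ∎

**Lemma 3.6.** *If $(1,z)\in\Gamma$, then $z\in\mathbf H(C)$ and $z$ is central in $\mathbf H$.*

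*Proof.* Tightness gives $z\in\mathbf H(C)$. By Lemma 3.5, we can choose an element of $G$ generic over a set of coset representatives for $E$, and translate it into $E$. So $\Gamma$ contains a chart $(g,g')$. Then $(1,g'zg'^{-1})\in\Gamma$, and hence $g'zg'^{-1}\in\mathbf H(C)$. Thus the $C$-morphism $y\mapsto yzy^{-1}$ sends a generic point of the connected group $\mathbf H$ to a $C$-point. It is therefore constant. ∎

**Lemma 3.7.** *There are a definable map $t:G\to\mathbb K^l$ and a small family of constructible sets $\Theta\subseteq\Omega^l\times\mathbf H(\Omega)$, each with finite fibres over $\Omega^l$, such that*
$$\Gamma=\bigcup_\Theta\{(g,h)\in P:(t(g),h)\in\Theta\}.$$

*Proof.* Choose $\alpha_1,\dots,\alpha_{4n+1}\in X$, each generic over $o$ and its predecessors. Let $\gamma=(g,h)\in P$. Since $\dim(\gamma)\le2n$, the sequence $\dim(\gamma/o,\alpha_1,\dots,\alpha_i)$, for $0\le i\le 4n+1$, drops at most $2n$ times. If it does not drop at step $i$, then $\alpha_i$ is generic over $(o,\gamma)$. For such $i$, the element $\alpha_i$ is a witness for $\gamma$ exactly when $\alpha_i\gamma$ and $\alpha_i\gamma o^{-1}$ are tight. By Lemma 3.4, $\gamma\in\Gamma$ is therefore equivalent to:

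> $\gamma$ is tight, and for at least $2n+1$ indices $i$, both $\alpha_i\gamma$ and $\alpha_i\gamma o^{-1}$ are tight.

Let $t(g)$ list the values of $\pi$ at the first coordinates of $\gamma$, the $\alpha_i\gamma$, and the $\alpha_i\gamma o^{-1}$. Two tuples are interalgebraic over $C$ exactly when they satisfy some finite-to-finite constructible relation over $C$. So the condition above is a small disjunction of constructible conditions on $(t(g),h)$. The clause that $\gamma$ is tight makes each of them have finite fibres. ∎

### 3.4. A definable map with finite error

By Lemma 3.7, $E$ is a small union of definable sets. By Lemma 3.5, a small family of left translates of these sets covers $G$, so finitely many do. Hence $E$ has finite index. It is also definable, being the union of those of the finitely many translates that lie in $E$.

By saturation again, there is a finite union $\Theta$ of the sets in Lemma 3.7 such that the finite set
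$$S_g=\{h:(t(g),h)\in\Theta\}$$
is nonempty for every $g\in E$. By Lemma 3.6, the set
$$D=\bigcup_{x,y\in E}S_xS_yS_{xy}^{-1}$$
consists of central $C$-points of $\mathbf H$. For each finite $D'\subseteq\mathbf H(C)$, the condition $S_xS_yS_{xy}^{-1}\subseteq D'$ on $(x,y)$ is definable. These conditions form a small directed cover of $E^2$, so $D$ is finite. Note that $S_gS_g^{-1}\subseteq DD^{-1}$ for every $g\in E$.

The group $\Lambda=\langle D\rangle$ is finitely generated and central. Replace $\mathbf H$ by its quotient by the finite torsion subgroup of $\Lambda$, and replace $\Theta,S_g,D,\Lambda$ by their images. We still have $[h]=[g]$ for $h\in S_g$. Now $\Lambda$ is free abelian, so it has a translation-invariant linear order. Let $f(g)$ be the unique $h\in S_g$ with
$$S_gh^{-1}\subseteq\{d\in DD^{-1}:d\ge1\}.$$
Then $f(x)f(y)\in Df(xy)$. Moreover, $f(g)$ is uniformly definable in the field $\Omega$ from $t(g)$ and finitely many fixed parameters.

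### 3.5. Descent

Choose a finite extension $\mathbb L/\mathbb K$ that contains these parameters and over which $\mathbf H$ and the points of $D$ are defined. Since $\mathbb L$ is perfect, $f$ takes values in $\mathbf H(\mathbb L)=\mathbf R(\mathbb K)$, where $\mathbf R$ is the Weil restriction of $\mathbf H$ from $\mathbb L$ to $\mathbb K$. By quantifier elimination in $\Omega$, the map $f:E\to\mathbf R(\mathbb K)$ is definable in $\mathbb K$. The group $\Lambda$ is central in $\mathbf R$.

Over a fixed small field, the point $f(g)\in\mathbf R(\mathbb K)$ is interalgebraic with $\pi(g)$: one direction is Lemma 2.1 and the other is tightness. So $Y=f(E)$ has dimension $n$. Any finite product of copies of $Y$ and $Y^{-1}$ lies in finitely many $\Lambda$-translates of $Y$, and so has dimension at most $n$.

Let $V$ be an $n$-dimensional irreducible component of the Zariski closure of $Y$ over $\Omega$. Then $V\cap Y$ is dense in $V$. Choose $y\in V\cap Y$ and put $\mathbf H'=y^{-1}V$. This variety contains $1$, and is defined over $\mathbb K$ because its $\mathbb K$-points are dense. The closure of $\mathbf H'\mathbf H'^{-1}$ is irreducible, has dimension at most $n$, and contains $\mathbf H'$. So it equals $\mathbf H'$, and $\mathbf H'$ is a connected algebraic subgroup of $\mathbf R$.

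Similarly, the closure of $Y\mathbf H'$ has dimension $n$, so $Y$ meets only finitely many left cosets of $\mathbf H'$. Since $f$ induces a homomorphism $E\to\mathbf R(\mathbb K)/\Lambda$, the set
$$E'=f^{-1}(\Lambda\,\mathbf H'(\mathbb K))$$
is a subgroup of finite index. It is the preimage of finitely many distinct cosets $\lambda_i\mathbf H'(\mathbb K)$ with $\lambda_i\in\Lambda$, so it is definable. Define $f'(g)=\lambda_i^{-1}f(g)$ on the preimage of the $i$th coset. Replace $E'$ by its normal core in $G$.

The map $f':E'\to\mathbf H'(\mathbb K)$ satisfies (1) of Theorem B for a finite central set. Since $f'(g)$ is still interalgebraic with $\pi(g)$ over a fixed small field, $\dim f'(E')=n$. For the same reason, $\pi$ takes finitely many values on each fibre of $f'$, and their number is uniformly bounded.

Finally, fix the formulas defining $E'$, $\mathbf H'$, $f'$ and the finite central set. The following are first-order conditions, over $K$, on their parameters:

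* $E'$ is a normal subgroup of the given index;
* $\mathbf H'$ is a geometrically connected algebraic group of dimension $n$;
* (1) holds, with the given number of central points;
* $\dim f'(E')=n$;
* $\pi$ takes at most the given number of values on each fibre of $f'$.

As $K\prec\mathbb K$, the parameters can be chosen in $K$. The fourth condition gives (2), and the fifth gives (3) by Lemma 2.1. This proves Theorem B. ∎

## 4. Proof of Corollary D

In the setting of Theorem B, let $\mathbf Z$ be the centre of $\mathbf H$. The quotient of a connected algebraic group by its centre is affine. So $f$ induces a definable homomorphism
$$\rho:E\to(\mathbf H/\mathbf Z)(K)\subseteq\mathrm{GL}_m(K),$$
with Zariski dense image in $\mathbf H/\mathbf Z$.

**(1)** Here $G$ has no proper definable subgroup of finite index. So $E=G$, and every element with a finite conjugacy class is central. If $\rho$ were trivial, $f$ would take only finitely many values on commutators. There would then be finitely many commutators, and $G$ would be abelian. So $\ker\rho$ is finite, and hence central.

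The group $Z(G)$ is finite, and $\rho(Z(G))$ is central in $\mathbf H/\mathbf Z$ by density. Dividing $\mathbf H/\mathbf Z$ by it gives an affine group in whose $K$-points $G/Z(G)$ embeds definably.

**(2)** We may work in $\mathbb K$, since the conclusion descends to $K$. Let $F$ be an interpretable field that is not purely imaginary, and apply Theorem B to $G=\mathrm{SL}_3(F)$. Every proper normal subgroup of $G$ is finite and central, so $E=G$. Also $\dim\mathbf H>0$, since $G$ is not purely imaginary.

Suppose $\rho$ is trivial. Then $\mathbf H$ is commutative. As $G$ is perfect, the homomorphism $G\to\mathbf H(\mathbb K)/\langle D\rangle$ is trivial. So $f(G)$ is countable, hence finite, contradicting density.

Thus $\ker\rho$ is central, and $\rho$ is injective on the $(1,2)$ root subgroup $U\cong(F,+)$. Let $\mathbf U$ be the Zariski closure of $\rho(U)$. It is commutative, of dimension $d=\dim\rho(U)>0$. For $\lambda\in F^\times$, conjugation by $\rho(\operatorname{diag}(\lambda,1,\lambda^{-1}))$ is an automorphism of $\mathbf U$ that acts on $\rho(U)$ as multiplication by $\lambda$. By density, this gives a ring homomorphism $F\to\operatorname{End}(\mathbf U)$. Differentiating gives a definable unital ring homomorphism $F\to\operatorname{End}_{\mathbb K}(\operatorname{Lie}\mathbf U)$.

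Let $V$ be a minimal nonzero $F$-invariant $\mathbb K$-subspace of $\operatorname{Lie}\mathbf U$. The $\mathbb K$-algebra $L$ generated by $F$ in $\operatorname{End}_{\mathbb K}(V)$ is commutative and has the faithful simple module $V$. So $L$ is a field with $[L:\mathbb K]=\dim V\le d$, and $F$ embeds definably in $L$. If this embedding were not onto, $L$ would contain a definable copy of $F^2$, which has dimension $2d>d$. So $F\cong L$. ∎

## 5. Proofs of Theorems C and A(1)

### 5.1. Bounded cocycles

A *cocycle* on a group $G$ is a function $c:G^2\to\mathbb R$ satisfying
$$c(x,y)+c(xy,z)=c(y,z)+c(x,yz).$$
For $b:G\to\mathbb R$, put $\delta b(x,y)=b(x)+b(y)-b(xy)$. Given a cocycle $c$, define
$$b_m(x)=\frac1m\sum_{i=1}^m c(x^i,x).$$
If $c=\delta b$ with $b$ bounded, then $b_m(x)=b(x)+(b(x)-b(x^{m+1}))/m$. Hence $b=\lim b_m$, so $\|b\|_\infty\le\|c\|_\infty$ and
$$\|b_m-b\|_\infty\le 2\|c\|_\infty/m.\tag{5.1}$$

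Say that a second countable locally compact group has *property (V)* if every bounded Borel cocycle on it equals $\delta b$ for some bounded $b$. This is a form of the vanishing of second bounded cohomology, which for semisimple $p$-adic groups is known from the work of Burger and Monod [BM]. We give a direct proof of the pointwise statement that we need.

Recall that a *quasimorphism* is a real function $q$ with $\delta q$ bounded. It is *homogeneous* if $q(x^m)=mq(x)$ for all $m\in\mathbb Z$. Every quasimorphism has a homogenization $\lim q(x^m)/m$. A homogeneous quasimorphism is conjugation-invariant, is zero if it is bounded, and factors through the quotient by any normal subgroup on which it vanishes; see [Ca, §2.2].

**Lemma 5.1.**

1. *Compact groups and virtually solvable groups have (V).*
2. *Property (V) passes to quotients by closed normal subgroups.*
3. *If $N$ is a closed normal subgroup of $G$, and $N$ and $G/N$ have (V), then $G$ has (V).*
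4. *If $\mathbf S$ is a simply connected almost $\mathbb Q_p$-simple group, then $\mathbf S(\mathbb Q_p)$ has (V).*

*Proof.* For (1), let $b(x)$ be the average of $c(x,z)$ over $z$, with respect to Haar measure or to a left-invariant mean on all bounded functions. Averaging the cocycle identity gives $c=\delta b$.

For the other parts, let $c$ be a bounded Borel cocycle on $G$. Subtracting a constant, assume $c(1,1)=0$. Form the central extension $\widetilde G=G\times\mathbb R$ with product
$$(x,s)(y,t)=(xy,\ s+t+c(x,y)).$$
The second coordinate is a quasimorphism. Its homogenization is $q(x,s)=s+b(x)$, where $b=\lim b_m$ is bounded and Borel. Put $\omega=c-\delta b$. For any lifts $\tilde x,\tilde y$ of $x,y$,
$$\omega(x,y)=q(\tilde x\tilde y)-q(\tilde x)-q(\tilde y).$$
By (5.1), $c$ is the coboundary of a bounded function exactly when $\omega=0$. The formation of $\omega$ commutes with pullback along homomorphisms, which proves (2).

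Let $\sigma(x)$ be the unique lift of $x$ with $q(\sigma(x))=0$. On every closed subgroup with (V), $\omega$ vanishes, so $\sigma$ is a homomorphism there.

(3) The subgroup $\sigma(N)$ is normal in $\widetilde G$, because $q$ is conjugation-invariant. So $q$ factors through $\widetilde G/\sigma(N)$, and $\omega$ descends to a bounded cocycle on $G/N$. This cocycle is Borel, since $G\to G/N$ has a Borel section. It is therefore the coboundary of a bounded function, and so is $c=\omega+\delta b$.

(4) If $\mathbf S$ is anisotropic, then $G=\mathbf S(\mathbb Q_p)$ is compact. Otherwise Bruhat–Tits theory provides a Tits system $(B,N)$ in $G$, with $B$ compact open, $N$ closed, and $N/(N\cap B)$ an affine Weyl group [PR, §3.4]. By a theorem of Tits [Se, II.1.7], $G$ is the sum of $N$ and the subgroups $P_s=B\cup BsB$, amalgamated along their intersections. Here $s$ ranges over the simple reflections.

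Each $P_s$ is compact, and $N$ is an extension of a virtually abelian group by a compact normal subgroup. So these subgroups have (V). The restrictions of $\sigma$ to them therefore extend to a homomorphism $\tau:G\to\widetilde G$, which is a section of the projection. The homogeneous quasimorphism $q\circ\tau$ vanishes on $B$ and $N$. Since $G=BNB$, it is bounded, hence zero. Thus $\sigma=\tau$ is a homomorphism, and $\omega=0$. ∎

A group definable in $\mathbb Q_p$ has a canonical structure of second countable $p$-adic Lie group [P1], in which definable sets are Borel. Definable exact sequences are exact sequences of topological groups [JY2, §2.6].

**Proposition 5.2.** *Every group definable in $\mathbb Q_p$ has (V).*

*Proof.* By [JY2, Lemma 2.11], such a group has a definable virtually abelian normal subgroup whose quotient is a definable subgroup of some $\mathrm{GL}_m(\mathbb Q_p)$. The latter is open in the group of $\mathbb Q_p$-points of its Zariski closure. By Lemma 5.1, it suffices to treat an open subgroup $U$ of $\mathbf L(\mathbb Q_p)$, with $\mathbf L$ linear algebraic.

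The group $\mathbf L$ has a subnormal series over $\mathbb Q_p$ whose factors are finite, solvable, or almost $\mathbb Q_p$-simple. Surjective homomorphisms of algebraic groups induce open maps on $\mathbb Q_p$-points. So Lemma 5.1(1) and (3) reduce us to the case where $\mathbf L$ is almost $\mathbb Q_p$-simple.

Let $\mathbf S\to\mathbf L$ be the simply connected cover, and let $U'\le\mathbf S(\mathbb Q_p)$ be the preimage of $U$. The image of $U'$ is open, normal and of finite index in $U$, so it suffices to treat $U'$.

If $\mathbf S$ is anisotropic, then $U'$ is compact. Otherwise $\mathbf S(\mathbb Q_p)$ is generated by unipotent elements, by Platonov's theorem [PR, Theorem 7.6]. By a theorem of Tits [Pr], each of its proper open subgroups is then compact. Thus $U'$ is compact or equal to $\mathbf S(\mathbb Q_p)$, and Lemma 5.1 applies. ∎

### 5.2. Definable cocycles

A function with finite image is *definable* if its fibres are. The relation between cocycles with finite image and model-theoretic connected components was studied in [GK].

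**Proposition 5.3.** *Let $G$ be definable in a $p$-adically closed field $K$, and let $c:G^2\to\mathbb Z$ be a definable cocycle with finite image.*

1. *The definable functions $b_m$ converge uniformly to a bounded function $b$ with $c=\delta b$.*
2. *If $K$ is a $p$-adic field, then $b$ has finite image and is definable.*

*Proof.* (1) Put $R=\max|c|$. Suppose first that $K$ is a $p$-adic field. Choosing a basis of $K$ over $\mathbb Q_p$, we may regard $G$ and $c$ as definable in $\mathbb Q_p$. Proposition 5.2 and (5.1) give
$$\|b_m-b_l\|_\infty\le\frac{2R}m+\frac{2R}l,\qquad\|\delta b_m-c\|_\infty\le\frac{6R}m.\tag{5.2}$$
Fix $l$, $m$ and formulas for $G$ and for the fibres of $c$. A single first-order sentence says that (5.2) holds for all parameters for which these formulas define a group and a cocycle. So (5.2) holds in every $p$-adically closed field, and (1) follows.

(2) Again regard $G$ and $c$ as definable in $\mathbb Q_p$, and apply (1) in a monster model $\mathbb M\succ\mathbb Q_p$. Since $\delta b$ is integer-valued, $\chi=b\bmod\mathbb Z$ is a homomorphism $G(\mathbb M)\to\mathbb R/\mathbb Z$. It is a uniform limit of definable functions with finite image, so preimages of closed sets are type-definable. Hence $\chi$ induces a continuous homomorphism on $G(\mathbb M)/G^{00}$ with its logic topology.

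By [JY2, Theorem 1.2], $G^{00}=G^0$ for every group definable over $\mathbb Q_p$. So $G(\mathbb M)/G^{00}$ is profinite, and $\chi$ has finite image. As $b$ is bounded, it too has finite image. For large $m$, $b(x)$ is the element of this finite image nearest to $b_m(x)$. Since $b_m$ is definable in $K$, so is $b$. ∎

**Proof of Theorem C.** Take $E,\mathbf H,D,f$ from Theorem B. After dividing $\mathbf H$ by the torsion subgroup of $\langle D\rangle$, we have an isomorphism $\iota:\mathbb Z^r\to\langle D\rangle$. Write
$$f(x)f(y)=\iota(c(x,y))\,f(xy).$$
Since $D$ is central, associativity shows that $c:E^2\to\mathbb Z^r$ is a cocycle. It is definable and has finite image. Apply Proposition 5.3(1) to each coordinate to write $c=\delta b$, with $b=\lim b_m:E\to\mathbb R^r$. Then $\chi=b\bmod\mathbb Z^r$ is a homomorphism of the required kind.

Fix $m$ with $\|b_m-b\|_\infty<1/2$. Let $e(x)\in\mathbb Z^r$ be obtained by rounding the coordinates of $b_m(x)$, and set
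$$\phi(x)=\iota(e(x))^{-1}f(x).$$
This map is definable and finite-to-one. On $\ker\chi$ we have $e=b$. So for $x,y\in\ker\chi$,
$$\phi(x)\phi(y)=\iota\big(c(x,y)-b(x)-b(y)\big)f(xy)=\iota(-b(xy))f(xy)=\phi(xy).$$
In a monster model, $\ker\chi$ is type-definable of bounded index, so it contains $G^{00}$. ∎

**Proof of Theorem A(1).** Take $K=k$ in the preceding proof. By Proposition 5.3(2), $\ker\chi$ is definable and has finite index in $G$. Let $E_0$ be its normal core and put $F=G/E_0$. A choice of coset representatives gives the usual embedding of $G$ into the wreath product $E_0^F\rtimes F$, and this embedding is definable. Applying $\phi$ in each coordinate gives a definable homomorphism
$$G\to(\mathbf H^F\rtimes F)(k)$$
with finite kernel. Replace the target by the Zariski closure of the image. The image is then a definable subgroup of full dimension. It has nonempty interior, so it is open. ∎

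## 6. Proof of Theorem A(2)

Put $k=\mathbb Q_p$, and let $U\le\mathbf H(k)$ be open. Compact open subsets of $\mathbf H(k)$ are definable, being finite unions of traces of balls in affine charts. If $A\le U$ is a closed cocompact subgroup, then $U=QA$ for some compact open $Q\subseteq U$. Therefore:

$(*)$ *If $U$ has a closed cocompact definable subgroup, then $U$ is definable.*

**Step 1: reduction to split solvable groups.** We argue as in [JY2, §3.2]. Let $\mathbf L$ be the largest connected affine subgroup of $\mathbf H$, and let $\mathbf B$ be a maximal connected $k$-split solvable subgroup of $\mathbf L$. By Chevalley's theorem $\mathbf H/\mathbf L$ is proper. So $\mathbf H(k)/\mathbf L(k)$ is compact, being an open subgroup of $(\mathbf H/\mathbf L)(k)$. The space $\mathbf L(k)/\mathbf B(k)$ is compact by [PR, Theorem 3.1]. Hence $\mathbf H(k)/\mathbf B(k)$ is compact.

The $U$-orbits in this space are open, hence closed. So $U\cap\mathbf B(k)$ is cocompact in $U$. By $(*)$, we may assume that
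$$\mathbf H=\mathbf T\ltimes\mathbf N,$$
with $\mathbf T$ a split torus and $\mathbf N$ unipotent. Now $\mathbf H$ is connected, so $U$ is Zariski dense. Let $\mathfrak n$ be the Lie algebra of $\mathbf N$ over $k$. The map $\exp:\mathfrak n\to\mathbf N(k)$ is a homeomorphism.

**Step 2: removing one-parameter subgroups.** Let $\mathfrak w$ be the Lie algebra generated by all $X\in\mathfrak n$ with $\exp(kX)\subseteq U$, and let $\mathbf W\le\mathbf N$ be the corresponding algebraic subgroup. The group generated by these subgroups $\exp(kX)$ maps onto $\mathfrak w/[\mathfrak w,\mathfrak w]$. Taking iterated commutators, it covers every factor of the lower central series of $\mathbf W$ on $k$-points. So it equals $\mathbf W(k)$, and $\mathbf W(k)\subseteq U$.

The dense subgroup $U$ normalizes $\mathbf W$, so $\mathbf W$ is normal in $\mathbf H$. The group $U$ is the full preimage of its image in $(\mathbf H/\mathbf W)(k)$, which is open. One-parameter subgroups of $\mathbf N/\mathbf W$ lift to $\mathbf N$. Passing to $\mathbf H/\mathbf W$, we may therefore assume that $U$ contains no $\exp(kX)$ with $0\ne X\in\mathfrak n$.

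**Step 3: the group $U_0=U\cap\mathbf N(k)$ is compact.** The set $\log U_0\subseteq\mathfrak n$ is closed and stable under multiplication by $\mathbb Z$, hence by $\mathbb Z_p$. Suppose it is unbounded. Choose $X_i\in\log U_0$ with sup-norms $\|X_i\|=p^{m_i}\to\infty$. After passing to a subsequence, $p^{m_i}X_i$ converges to some $X\neq0$. For each $s\in k$ we have $sp^{m_i}\in\mathbb Z_p$ for large $i$, so $sX\in\log U_0$. This contradicts Step 2.

**Step 4: reduction to a split torus.** The set $\log U_0$ is a compact neighbourhood of $0$ that is invariant under $\operatorname{Ad}(U)$. So for $u\in U$, all eigenvalues of $\operatorname{Ad}(u)$ on $\mathfrak n$ have absolute value $1$. These eigenvalues are the numbers $\psi_j(t)$, where $t$ is the $\mathbf T$-component of $u$ and the $\psi_j$ are the weights of $\mathbf T$ on $\mathfrak n$.

Let $\mathbf S$ be the identity component of $\bigcap_j\ker\psi_j$. It is a central split torus. Choose a subtorus $\mathbf T'$ with $\mathbf T=\mathbf S\times\mathbf T'$, so that
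$$\mathbf H=\mathbf S\times(\mathbf T'\ltimes\mathbf N).$$
Let $U'$ be the projection of $U$ to the second factor. It is open, and we claim that it is compact.

The $\psi_j$ generate a finite-index subgroup of the character group of $\mathbf T'$. So the image of $U'$ in $\mathbf T'(k)$ is a bounded open subgroup, hence compact.

The kernel $U'\cap\mathbf N(k)$ is the projection of $U_1=U\cap(\mathbf S\times\mathbf N)(k)$. The group $U_1$ is compactly generated, because $U_0$ is compact and $U_1/U_0$ is an open subgroup of $\mathbf S(k)$. So $U'\cap\mathbf N(k)$ is closed and compactly generated. But every compact subset of $\mathbf N(k)$ lies in a compact subgroup: in unitriangular matrices, it lies in the group defined by $v(x_{ij})\ge-m(j-i)$ for $i<j$, once $m$ is large. So $U'\cap\mathbf N(k)$ is compact, which proves the claim.

Thus $A=U\cap\mathbf S(k)$ is cocompact in $U$. By $(*)$, it remains to show that $A$ is definable.

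**Step 5: split tori.** This case is known [PY], and we recall the argument. Identify $\mathbf S(k)$ with $(k^\times)^r$, and let $v:(k^\times)^r\to\mathbb Z^r$ be the coordinatewise valuation. The subgroup $v(A)$ is given by linear equations and congruences, so
$$A^*=v^{-1}(v(A))=A\cdot(\mathbb Z_p^\times)^r$$
is definable. As $A$ is open, it has finite index $m$ in $A^*$. So $A$ contains the definable group of $m$th powers of elements of $A^*$. This group has finite index in $A^*\cong v(A)\times(\mathbb Z_p^\times)^r$. Hence $A$ is a finite union of its cosets, and is definable. ∎
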